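\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\spec}{\operatorname{Spec}}

\title[The Bloch--Nordsieck exponent in non-relativistic QED]{The Bloch--Nordsieck exponent and anomalous local decay for the dressed electron in non-relativistic QED}
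\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a free electron in the standard model of non-relativistic QED, with recoil, without infrared regularization, and at any value of the fine-structure constant. For almost every total momentum $|P|<1$, we show that the spectral density at a height $\eps$ above the mass shell behaves like $\eps^{\beta-1}$, and that local decay takes place at the rate $t^{-\beta}$. Here $\beta$ is the Bloch--Nordsieck exponent, evaluated at the exact velocity $\nabla E(P)$. We also prove the law $\eps^\beta$ for the probability that a suddenly deflected electron ends up within $\eps$ of its mass shell. The proofs combine an exact factorization of the semigroup, the finite curvature of the mass shell, and Mourre's theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

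An electron cannot change its velocity without emitting infinitely many photons of small energy. This was discovered by Bloch and Nordsieck \cite{BN}, and Pauli and Fierz \cite{PF} introduced what is now called the standard model of non-relativistic QED in order to examine their argument. In its quantitative form \cite{YFS,We}, the theory predicts that the probability of radiating less than an energy $\eps$ vanishes like $\eps^\beta$. The exponent depends only on the charge and on the initial and final velocities. For the same reason, the electron propagator should have a branch point on the mass shell in place of a pole \cite{Ab,Sc}. These predictions underlie the treatment of radiative corrections in QED. They are obtained by neglecting the recoil of the electron, or by resumming a formal perturbation series.

Mathematically, the question is how a self-adjoint operator behaves near the bottom of its spectrum. For an atom with a fixed nucleus and small coupling, Bony and Faupin \cite{BF} proved that the weighted resolvent remains bounded down to the ground state energy, once the ground state is projected out. They also proved local decay at any rate $t^{-s}$, $s<2$. For a free electron of total momentum $P$, Chen, Faupin, Fr\"ohlich and Sigal \cite{CFFS} obtained a limiting absorption principle, again at small coupling. As noted in \cite{BF}, their bounds are not uniform as the energy approaches the mass shell $E(P)$. The difference between the two problems is that the coupling to soft photons is infrared regular for an atom and critical for a moving charge.

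In this paper we determine the threshold behaviour for the free electron, at every coupling. We find the singularity of the spectral density, the singularity of the resolvent and the rate of local decay, each with its leading term. All are governed by the Bloch--Nordsieck exponent, and the only effect of recoil on this exponent is to replace the bare velocity by $\nabla E(P)$.

Let us describe the method. In the coherent representation attached to $v=\nabla E(P)$, the Hamiltonian takes the form
\[
K=\d\Gamma(|k|-v\cdot k)+\tfrac12w^2+\mathrm{const},
\]
where $w$ is the fluctuation of the velocity around $v$. The initial state carries the wrong photon cloud. We move this cloud through the semigroup $e^{-\tau K}$ by an exact identity. This extracts a scalar factor of order $\tau^{-\beta}$, and leaves a time-dependent perturbation which is, roughly, $s^{-1}w$ at time $s$. Such a perturbation is not integrable. However, if the mass shell has finite curvature at $P$, then
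\begin{equation}\label{i1}
|\la u,wu\ra|\lesssim\|u\|\,\|K^{1/2}u\|,
\end{equation}
and with this inequality the perturbation has a convergent effect. All errors are multiplied by $\tau^{-\beta}$, so that neither $\beta$ nor the coupling needs to be small. To pass from imaginary to real time we use a Mourre inequality at each energy scale and a dyadic decomposition, as in \cite{FGS,BF}.

The model is defined in Subsection \ref{s11}. Our results are stated and compared with the literature in Subsection \ref{s12}. Section \ref{s2} contains the abstract tools, the infrared decomposition and the Mourre estimate. The factorization of the semigroup is carried out in Section \ref{s3}, and the main theorems are proven in Section \ref{s4}. Appendix \ref{aA} deals with the mass shell and its ground states, and Appendix \ref{aB} with multiple commutators.

\subsection{Definition of the model}\label{s11}

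The electron is spinless. Its bare mass, $\hbar$ and the speed of light are equal to $1$. Let $\F$ be the symmetric Fock space over $\h:=\mathrm L^2(\R^3\times\{1,2\})$, with vacuum $\Omega$. We suppress the polarization index $\lambda$ when possible, and integrals over $k$ include a sum over it. Scalar products are antilinear in the first argument. We set
\[
\Phi(\xi):=a^*(\xi)+a(\xi),\qquad W(\xi):=e^{a^*(\xi)-a(\xi)},\qquad H_f:=\d\Gamma(|k|),\qquad P_f:=\d\Gamma(k).
\]
At total momentum $P\in\R^3$, the Hamiltonian is
\begin{equation}\label{HP}
H(P):=\frac12\big(P-P_f+\Phi(h)\big)^2+H_f,\qquad h(k,\lambda):=\frac{\sqrt\alpha}{2\pi}\,\frac{\kappa(k)}{|k|^{1/2}}\,\mathbf e_\lambda(k).
\end{equation}
Here $\alpha>0$ is the fine-structure constant, and the $\mathbf e_\lambda(k)=\mathbf e_\lambda(k/|k|)$ are real polarization vectors. The ultraviolet cutoff $\kappa$ is real, bounded, radial, compactly supported and equal to $1$ near $0$. Since $\Phi(h)$ is bounded relative to $H_f^{1/2}$, the form \eqref{HP} is closed on $\D:=D(P_f)\cap D(H_f^{1/2})$ for every $\alpha$. We put $E(P):=\inf\spec H(P)$.

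We call $P$ \emph{regular} if $E$ is differentiable at $P$ and there are $C>0$ and $c\in(0,1)$ such that, with $v:=\nabla E(P)$ and for all $q\in\R^3$,
\begin{equation}\label{reg}
E(P+q)\ge E(P)+v\cdot q-C|q|^2,\qquad E(P+q)\ge E(P)-(1-c)|q|.
\end{equation}
The first condition says that the mass shell has finite curvature at $P$. The second excludes Cherenkov radiation and implies $|v|\le1-c$. The following lemma is proven in Appendix \ref{aA}.

\begin{lemma}\label{lreg}
For every $\alpha>0$, almost every $P$ with $|P|<1$ is regular. The regular momenta with $\nabla E(P)\ne0$ form a set of positive measure.
\end{lemma}

Let $g$ have compact support and $|k|^{1/2}g\in\h$. We denote by $H(P)[g]$ the operator obtained from $H(P)$ by replacing $a(k)$ with $a(k)+g(k)$. It is the Hamiltonian in the coherent representation defined by $g$. Its form is closed on $\D$ and depends continuously, in norm, on $|k|^{1/2}g\in\h$ (for a fixed support). If $g\in\h$, then $H(P)[g]=W(g)^*H(P)W(g)$. By continuity, $\inf\spec H(P)[g]=E(P)$ for all $g$.

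The photon cloud of a charge moving with velocity $v$, $|v|<1$, is
\[
f_v(k):=-\frac{v\cdot h(k)}{|k|-v\cdot k}.
\]
It is homogeneous of degree $-3/2$ near $0$, and does not belong to $\h$ unless $v=0$. If $P$ is regular, then $H(P)[f_{\nabla E(P)}]$ has a ground state (Proposition \ref{pgap}). We call it a \emph{dressed electron} of momentum $P$. The Bloch--Nordsieck exponent is
\begin{equation}\label{beta}
\beta(v,v'):=\frac{\alpha}{4\pi^2}\int_{\mathbb S^2}\Big|n\wedge\Big(\frac{v}{1-v\cdot n}-\frac{v'}{1-v'\cdot n}\Big)\Big|^2\d n=\frac{2\alpha}{\pi}(\vartheta\coth\vartheta-1),
\end{equation}
where $\vartheta$ is the relative rapidity of $v$ and $v'$; see \cite{We} for the evaluation of the integral. It is positive if $v\ne v'$, and $\beta(v,0)\sim\frac{2\alpha}{3\pi}|v|^2$ as $v\to0$.

\subsection{Main results}\label{s12}

Let $Q_\sigma$ be the orthogonal projection onto the states that contain no photon with $|k|\le\sigma$. These projections serve as weights. They fix the bare electron $\Omega$, and tend strongly to $1$ as $\sigma\to0$.

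In the next three statements, $\alpha>0$ and $\sigma_*>0$ are arbitrary, $P$ is regular, $v=\nabla E(P)\neq0$, and
\[
H:=H(P)-E(P),\qquad Q:=Q_{\sigma_*},\qquad\beta:=\beta(v,0).
\]

\begin{theorem}[Spectral density]\label{t1}
There is an operator $\Z\ge0$ of finite rank, non-zero if $\sigma_*$ is small enough, with the following property. For every $n\in\mathbb N$ there is $\eps_0>0$ such that, on $[0,\eps_0)$, the measure $Q\one_{\d\eps}(H)Q$ has a density $\rho$, of class $\mathrm C^n$ on $(0,\eps_0)$, and
\[
\Big\|\frac{\d^j}{\d\eps^j}\Big(\rho(\eps)-\frac{\eps^{\beta-1}}{\Gamma(\beta)}\Z\Big)\Big\|\lesssim\eps^{\beta-1-j+\frac18},\qquad0\le j\le n.
\]
\end{theorem}

\begin{corollary}[Limiting absorption principle]\label{c1}
The norm limits $Q(H-\eps\mp\ii0)^{-1}Q$ exist for small $\eps>0$. If $\beta<1$, then
\[
(-z)^{1-\beta}\,Q(H-z)^{-1}Q\longrightarrow\Gamma(1-\beta)\Z
\]
in norm as $z\to0$ in $\C\setminus[0,\infty)$, in any manner. If $\beta>1$, then $Q(H-z)^{-1}Q$ stays bounded as $z\to0$.
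\end{corollary}

\begin{theorem}[Local decay]\label{t2}
There is $\eps_0>0$ such that, for all $\chi\in\mathrm C_0^\infty((-\infty,\eps_0))$ equal to $1$ near $0$,
\[
Qe^{-\ii tH}\chi(H)Q=(\ii t)^{-\beta}\Z+\mathcal O\big(t^{-\beta-\frac18}\big),\qquad t\ge1,
\]
in operator norm.
\end{theorem}

We now turn to the Bloch--Nordsieck problem. A dressed electron $\psi'$ of momentum $P'$ receives a sudden momentum transfer $P-P'$. The operator $e^{\ii(P-P')\cdot x}$ changes the total momentum and leaves the photons untouched. Hence the state is still $\psi'$, in the representation $f_{v'}$, but it now evolves with $H(P)[f_{v'}]$. The energy in excess of $E(P)$ is the energy available for radiation. Its law is
\[
\mu(\d\eps):=\big\la\psi',\one_{\d\eps}\big(H(P)[f_{v'}]-E(P)\big)\psi'\big\ra,
\]
the dynamical structure factor of the electron.

\begin{theorem}[Bloch--Nordsieck formula]\label{t3}
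Let $\alpha>0$, let $P,P'$ be regular with velocities $v\ne v'$, and let $\psi'$ be a normalized dressed electron of momentum $P'$. There is $Z\in[0,\infty)$ such that, with $\beta=\beta(v,v')$,
\[
\mu([0,\eps])=\frac{Z}{\Gamma(1+\beta)}\,\eps^{\beta}+o(\eps^{\beta}),\qquad\eps\to0.
\]
\end{theorem}

The constants $\la\Omega,\Z\Omega\ra$ and $Z$ are the infrared finite parts of the wave function renormalization and of the squared form factor. Let $\mathcal R_n$ be the set of pairs $(\alpha,P)$ such that $P$ is regular, $\alpha,|P|,C\le n$ and $c\ge1/n$.

\begin{proposition}\label{ppos}
Fix $n$. As $\alpha\to0$, both $\la\Omega,\Z\Omega\ra$ and $Z$ tend to $1$, uniformly for $(\alpha,P),(\alpha,P')\in\mathcal R_n$. For any fixed $(\alpha,P)\in\mathcal R_n$, $Z$ tends to $1$ as $P'\to P$ with $(\alpha,P')\in\mathcal R_n$.
\end{proposition}

\begin{remark}
$i)$ When $\beta<1$, the weighted resolvent is unbounded at the threshold, in contrast with \cite{BF}. For $\alpha=1/137$ and $|v|=1/2$, the exponent in Theorem \ref{t2} is about $5\cdot10^{-4}$.

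$ii)$ By \cite{FP}, for a sharp cutoff and small $\alpha$, all momenta in a fixed ball around $0$ are regular, with constants independent of $\alpha$. At large coupling we do not exclude a null set of non-regular momenta. We also do not exclude that $\la\Omega,\Z\Omega\ra$ or $Z$ vanishes outside the regimes of Proposition \ref{ppos}.

$iii)$ Theorem \ref{t3} concerns a sudden momentum transfer. It is not a statement about the scattering matrix of a static potential.
\end{remark}

The rigorous study of the infrared problem with recoil began with Fr\"ohlich \cite{Fr}. For \eqref{HP}, Hasler and Herbst \cite{HH} proved that there is no ground state in Fock space if $\nabla E(P)\ne0$. For small $\alpha$, Chen and Fr\"ohlich \cite{CF} identified the coherent representation and bounded the number of soft photons above and below by multiples of the logarithm of the infrared cutoff. Scattering states were constructed in \cite{CFP}. Hasler and Siebert \cite{HS} proved that dressed electrons exist for almost every $|P|<1$ at any coupling. The idea of working at points where the mass shell is twice differentiable is theirs. Their existence result is reproved in Proposition \ref{pgap}, where we need it together with a gap property.

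These works show that the pole on the mass shell disappears. They do not determine what replaces it. To our knowledge, the exponent \eqref{beta} had been established only in simplified models, such as the van Hove Hamiltonians (see \cite{De}). For those, the factorization of Proposition \ref{pfac} reduces to the classical normal ordering formula for the semigroup.

\section{Preliminary results}\label{s2}

\subsection{Abstract setting}

We use three known results. The first can be found in \cite[Chapter 3]{LM}.

\begin{theorem}[Lions]\label{lions}
Let $\mathcal A_s$, $0\le s\le T$, be a measurable, uniformly bounded family of forms on $\D$, with $\re\mathcal A_s(u,u)\ge\delta\|u\|_\D^2-C\|u\|^2$ for some $\delta>0$. For each $y(0)\in\F$, the equation $y'+\mathcal A_sy=0$ has a unique solution in $\mathrm L^2(0,T;\D)\cap\mathrm H^1(0,T;\D^*)\subset\mathrm C([0,T];\F)$, and $\frac{\d}{\d s}\|y\|^2=-2\re\mathcal A_s(y,y)$.
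\end{theorem}

The solution is obtained by inverting a bounded operator which is affine in $\mathcal A$. It is therefore holomorphic in any parameter on which $\mathcal A$ depends holomorphically. The second result is from \cite{HSS}, in the form recalled in \cite[Section 2.1]{BF}.

\begin{theorem}[Hunziker, Sigal, Soffer]\label{hss}
Let $G,B$ be self-adjoint, with $G$ bounded and of class $\mathrm C^n(B)$, and let $0<s<n-1$. Assume that $\one_J(G)[G,\ii B]\one_J(G)\ge\delta\one_J(G)$ for an open interval $J$ and some $\delta>0$. Then, for $\chi\in\mathrm C_0^\infty(J)$,
\[
\big\|\la B\ra^{-s}e^{-\ii tG}\chi(G)\la B\ra^{-s}\big\|\lesssim\la t\ra^{-s}.
\]
\end{theorem}

Taking direct sums, one sees that the estimate is uniform over families for which $J$, $\delta$ and the bounds on $G$ and its commutators are fixed.

The third result is Karamata's theorem \cite[Theorem 1.7.1]{BGT}. If $\mu$ is a finite positive measure on $[0,\infty)$ and $T^\beta\int e^{-T\eps}\mu(\d\eps)\to Z\in[0,\infty)$ as $T\to\infty$, then $\eps^{-\beta}\mu([0,\eps])\to Z/\Gamma(1+\beta)$ as $\eps\to0$.

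\subsection{The Hamiltonian in the coherent representation}

From now on $P$ is regular, $v=\nabla E(P)$, $f:=f_v$ and $\omega(k):=|k|-v\cdot k\ge c|k|$. Let $w$ be the shifted velocity operator minus $v$, that is
\[
w:=\big(P-P_f+\Phi(h)\big)[f]-v=p_0-P_f+\Phi(\eta),\qquad\eta:=h-kf,
\]
with a constant $p_0\in\R^3$. The function $\eta$ is real, compactly supported, homogeneous of degree $-1/2$ near $0$, and $|\eta|\lesssim\sqrt\alpha|k|^{-1/2}$. Expand $\frac12(w+v)^2+H_f[f]$. Outside $w^2$, the terms linear in the field add up to $\Phi(v\cdot h+\omega f)=0$. Hence, for a constant $a_0$,
\begin{equation}\label{K}
K:=H(P)[f]-E(P)=\d\Gamma(\omega)+\tfrac12w^2+a_0,\qquad\inf\spec K=0.
\end{equation}
Since $K+q\cdot w+\frac12q^2=H(P+q)[f]-E(P)-v\cdot q$, we have
\begin{equation}\label{eq}
K+q\cdot w+\tfrac12q^2\ge e(q):=E(P+q)-E(P)-v\cdot q.
\end{equation}
The conditions \eqref{reg} read
\begin{equation}\label{eq2}
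e(q)\ge-C|q|^2,\qquad e(-q)+\omega(q)\ge c|q|.
\end{equation}
Optimizing in $q$ gives \eqref{i1}.

We shall also shift $a(k)$ by $g(k)$ and $a^*(k)$ by $\overline{\tilde g(k)}$, with independent $g,\tilde g$. This gives the form
\begin{equation}\label{Kgg}
K[g,\tilde g]:=K+a^*(\omega g)+a(\omega\tilde g)+\la\tilde g,\omega g\ra+V_{Y(g,\tilde g)},
\end{equation}
where
\[
Y(g,\tilde g):=\la\eta,g\ra+\la\tilde g,\eta\ra-\la\tilde g,kg\ra-a^*(kg)-a(k\tilde g),
\]
and $V_Y:=\frac12(w+Y)^2-\frac12w^2$. The square stands for the form $\la(w+Y^*)u,(w+Y)u'\ra$ on $\D$. Thus $K[g]=K[g,g]$.

\subsection{Infrared decomposition}

Let $\sigma_0$ be small, so that in particular $\kappa=1$ for $|k|\le\sigma_0$. For $0<\sigma\le\sigma_0$ write $\F=\F_{>\sigma}\otimes\F_{\le\sigma}$, and set
\begin{gather*}
\eta^\sigma:=\eta\one_{|k|\le\sigma},\qquad w_\sigma:=w-\Phi(\eta^\sigma),\qquad K_\sigma:=\d\Gamma(\omega)+\tfrac12w_\sigma^2+a_0,\\
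H_f^\sigma:=\d\Gamma(|k|\one_{|k|\le\sigma}),\qquad M:=H_f^\sigma+\sigma.
\end{gather*}
Let $K_{>\sigma}$ and $w_{>\sigma}$ be the restrictions of $K_\sigma$ and $w_\sigma$ to $\F_{>\sigma}$, and put $K_{>\sigma}(q):=K_{>\sigma}+q\cdot w_{>\sigma}+\frac12q^2$. The operators $K_\sigma$ and $w_\sigma$ are fibered over the configurations $(k_1,\dots,k_n)$ of soft photons. With $p:=\sum k_i$, their fibers are
\begin{equation}\label{fib}
K_{>\sigma}(-p)+\sum\omega(k_i)\qquad\text{and}\qquad w_{>\sigma}-p.
\end{equation}
Inequalities for vector-valued operators are understood componentwise. The number $\sigma_0$ and the constants in the next two lemmas are uniform on $\mathcal R_n$.

\begin{lemma}\label{lcut}
If $\sigma_0$ is small enough, then
\[
K_\sigma\ge cH_f^\sigma-C\sigma^2,\qquad M\lesssim K_\sigma+\sigma,\qquad\pm w_\sigma\lesssim M^{-1/2}(K_\sigma+\sigma).
\]
\end{lemma}

\begin{proof}
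We evaluate \eqref{eq} on vectors $u\otimes\Omega$. Since $\|\eta^\sigma\|\lesssim\sigma$, this gives
\begin{equation}\label{Kq}
K_{>\sigma}(q)\ge e(q)-C\sigma^2.
\end{equation}
By \eqref{eq2}, the fiber \eqref{fib} of $K_\sigma$ is at least $c|p|+\sum|k_i|-|p|-C\sigma^2$. As $|p|\le\sum|k_i|$, the first two inequalities follow.

In a fiber where $M\le1$, take $|q|^2=M$. Then
\[
K_\sigma+q\cdot w_\sigma+\tfrac12q^2\ge e(q-p)-C\sigma^2\ge-C'M,
\]
which gives the third inequality. Where $M\ge1$, it follows from $w_\sigma^2\lesssim K_\sigma+\sigma$ and $M\lesssim K_\sigma+\sigma$.
\end{proof}

We say that $Y=\xi_0+a^*(\xi_1)+a(\xi_2)$, with $\C^3$-valued $\xi_j$, is a \emph{soft field of size $\sigma$ and amplitude $A$} if
\[
|\xi_0|\le A\sigma,\qquad|\xi_1(k)|+|\xi_2(k)|\le A|k|^{-1/2}e^{-c|k|/\sigma}\one_{|k|\le\sigma_0}.
\]
We write $\|u\|_\sigma:=\|(K+\sigma)^{1/2}u\|$. The following lemma is the quantitative form of \eqref{i1}.

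\begin{lemma}\label{lsoft}
Let $\sigma\le\sigma_0$, with $\sigma_0$ small enough, and let $Y$ be a soft field of size $\sigma$ and amplitude $A$. For $u,u'\in\D$,
\begin{gather}
|(K-K_\sigma)(u,u')|\lesssim\sigma^{1/2}\|u\|_\sigma\|u'\|_\sigma,\label{KKs}\\
\|Yu\|\lesssim A\sigma^{1/2}\|u\|_\sigma,\qquad|\la wu,Yu'\ra|\lesssim A\sigma^{1/2}\|u\|_\sigma\|u'\|_\sigma.\label{wY}
\end{gather}
\end{lemma}

\begin{proof}
By density we may take $u,u'$ with finitely many photons of bounded momenta. Put $N(u):=\|(K_\sigma+\sigma)^{1/2}u\|$, and first let $|\xi|\le|k|^{-1/2}\one_{|k|\le\sigma}$. Then $\||k|^{-1/2}\xi\|\lesssim\sigma^{1/2}$ and $\|\xi\|\lesssim\sigma$, so that
\begin{equation}\label{aN}
\|a^\#(\xi)u\|\lesssim\sigma^{1/2}\|M^{1/2}u\|\lesssim\sigma^{1/2}N(u).
\end{equation}

Adding a soft photon $k$ to a configuration changes $M$ by $|k|$, and changes the fiber of $K_\sigma$ by $-k\cdot w_\sigma+\frac12k^2+\omega(k)$. By Lemma \ref{lcut}, both $M$ and $K_\sigma+\sigma$ change by bounded factors. The Cauchy--Schwarz inequality then gives
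\begin{align*}
N\big(M^{-1/2}a(\xi)u'\big)^2&\lesssim\sigma\int_{|k|\le\sigma}|k|\,N\big(M^{-1/2}a(k)u'\big)^2\d k\\
&\lesssim\sigma\,\big\la u',H_f^\sigma M^{-1}(K_\sigma+\sigma)u'\big\ra\le\sigma N(u')^2.
\end{align*}
Since $M$ commutes with $K_\sigma$ and $w_\sigma$, Lemma \ref{lcut} yields $|\la w_\sigma u,y\ra|\lesssim N(u)N(M^{-1/2}y)$. Hence
\begin{equation}\label{wN}
|\la w_\sigma u,a^\#(\xi)u'\ra|\lesssim\sigma^{1/2}N(u)N(u')
\end{equation}
for $a^\#=a$. The case $a^\#=a^*$ follows from
\[
\la w_\sigma u,a^*(\xi)u'\ra=\la a(\xi)u,w_\sigma u'\ra-\la a(k\xi)u,u'\ra
\]
and \eqref{aN}.

Now $K-K_\sigma=\frac12(w_\sigma+\Phi(\eta^\sigma))^2-\frac12w_\sigma^2$. By \eqref{aN} and \eqref{wN}, this form is bounded by $C\sigma^{1/2}N(u)N(u')$. For small $\sigma_0$, the norms $N$ and $\|\cdot\|_\sigma$ are thus uniformly equivalent, and \eqref{KKs} follows.

We also obtain \eqref{wY} when $\xi_1,\xi_2$ are supported in $|k|\le\sigma$. For the constant $\xi_0$ one uses $\pm w\lesssim\sigma^{-1/2}(K+\sigma)$, which is \eqref{eq} with $|q|^2=\sigma$. In general, split $\xi_1,\xi_2$ into the shells $2^{j-1}\sigma<|k|\le2^j\sigma$, and apply the result at the scale $\min(2^j\sigma,\sigma_0)$. This costs a factor $2^{3j/2}e^{-c2^{j-1}}$, which is summable.
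\end{proof}

Let $\Pi$ be the projection onto $\ker K$ and $d:=\dim\ker K$. The next proposition is proven in Appendix \ref{aA}.

\begin{proposition}\label{pgap}
We have $1\le d<\infty$. Uniformly on $\mathcal R_n$, every normalized $\psi\in\ker K$ satisfies
\begin{equation}\label{apsi}
\|a(k)\psi\|\lesssim\sqrt\alpha\,|k|^{-1}\one_{\operatorname{supp}\kappa}(k).
\end{equation}
For $\sigma$ small enough, the spectrum of $K_{>\sigma}$ in $(-\infty,c\sigma/4]$ consists of exactly $d$ eigenvalues, counted with multiplicity, and they are $\mathcal O(\sigma^{3/2})$.
\end{proposition}

It follows from \eqref{apsi} that
\begin{equation}\label{QPi}
\|(1-Q_\sigma)\Pi\|\lesssim\sigma^{1/2}.
\end{equation}
Conversely, an excited state of low energy must contain a soft photon.

\begin{corollary}\label{chardy}
For $\sigma$ small enough, $\|\one_{(0,c\sigma/8]}(K)Q_\sigma\|\lesssim\sigma^{1/2}$.
\end{corollary}

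\begin{proof}
Let $F\in\mathrm C_0^\infty((-1,c/4))$ equal $1$ on $[-1/2,c/8]$. By Proposition \ref{pgap}, $\Pi_\sigma:=F(K_\sigma/\sigma)Q_\sigma$ is an orthogonal projection of rank $d$. By \eqref{KKs} and the Helffer--Sj\"ostrand formula,
\[
F(K/\sigma)Q_\sigma=\Pi_\sigma+\mathcal O(\sigma^{1/2}).
\]
Multiplying by $\Pi$ and using \eqref{QPi}, we get $\Pi\Pi_\sigma=\Pi+\mathcal O(\sigma^{1/2})$. The two projections have the same finite rank, so $\Pi_\sigma=\Pi+\mathcal O(\sigma^{1/2})$. It remains to multiply the displayed equation by $\one_{(0,c\sigma/8]}(K)$.
\end{proof}

\subsection{The Mourre inequality and local decay at one scale}\label{s24}

As in \cite{FGS,BF}, the conjugate operator generates dilatations of the soft photons. Let $\varrho\in\mathrm C^\infty([0,\infty);[0,1])$ equal $1$ on $[0,1/2]$ and $0$ on $[3/4,\infty)$. Let $\phi_\theta$ be the flow of the vector field $\varrho(|k|/\sigma)k$. We set
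\[
u_\theta\xi:=|\det\phi_\theta'|^{1/2}\,\xi\circ\phi_\theta,\qquad e^{-\ii\theta B}:=\Gamma(u_\theta).
\]
For $n\ge1$, define
\[
G:=-(K/\sigma+1)^{-n},\qquad G_0:=-(K_\sigma/\sigma+1)^{-n}.
\]
The following lemma is proven in Appendix \ref{aB}.

\begin{lemma}\label{lcomm}
For $\sigma$ small enough, $G$ and $G_0$ are of class $\mathrm C^n(B)$, and for $0\le j\le n$,
\[
\|\operatorname{ad}^j_B(G_0)\|\le C_n,\qquad\|\operatorname{ad}^j_B(G-G_0)\|\le C_n\sigma^{1/2}.
\]
\end{lemma}

\begin{proposition}\label{pscale}
Let $I:=(c/32,c/8)$, $F\in\mathrm C_0^\infty(I)$ and $l\in\mathbb N$. For all $\sigma$ small enough and $t\in\R$,
\[
\big\|QF(H/\sigma)e^{-\ii tH}Q\big\|\lesssim\la\sigma t\ra^{-l}.
\]
\end{proposition}

\begin{proof}
Take $n=l+4$. Let $J\Subset\tilde J$ be the images of $I$ and of $(c/64,c/5)$ under the map $x\mapsto-(1+x)^{-n}$. Let $\chi\in\mathrm C_0^\infty(\tilde J;\R)$ equal $1$ on $J$.

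\emph{Mourre inequality.} The operators $G_0$ and $[G_0,\ii B]$ are fibered. In a fiber with $\sum|k_i|>\sigma/2$, Lemma \ref{lcut} gives $\chi(G_0)=0$. In the other fibers the flow is a dilatation to first order in $\theta$, and
\[
K_\sigma=K_{>\sigma}+\sum\omega(k_i)-p\cdot w_{>\sigma}+\tfrac12p^2.
\]
The last two terms and their derivatives along the flow are bounded, as forms, by $C\sigma^{1/2}(K_{>\sigma}+\sigma)$. So, up to errors $\mathcal O(\sigma^{1/2})$, the operators $G_0$ and $[G_0,\ii B]$ equal
\[
G_1:=-(1+X)^{-n}\qquad\text{and}\qquad n(1+X)^{-n-1}\sigma^{-1}\sum\omega(k_i),
\]
where $X:=\sigma^{-1}(K_{>\sigma}+\sum\omega(k_i))$. On the range of $\chi(G_1)$ we have $K_{>\sigma}\le c\sigma/5$, hence $K_{>\sigma}=\mathcal O(\sigma^{3/2})$ by Proposition \ref{pgap}. There, $\sum\omega(k_i)\ge c\sigma/128$. Together with Lemma \ref{lcomm}, this gives
\[
\chi(G)[G,\ii B]\chi(G)\ge\delta_n\chi(G)^2-C_n\sigma^{1/2},\qquad\delta_n>0.
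\]
For small $\sigma$, a uniform Mourre inequality holds on $J$.

We apply Theorem \ref{hss} with $s=l+2$. It shows that the spectral measure of $G$, multiplied on both sides by $\la B\ra^{-s}$, has a density on $J$ which is locally bounded in $\mathrm C^l$, uniformly in $\sigma$. Changing variables, we obtain
\begin{equation}\label{Bdec}
\big\|\la B\ra^{-s}F(K/\sigma)e^{-\ii tK}\la B\ra^{-s}\big\|\lesssim\la\sigma t\ra^{-l}.
\end{equation}

\emph{Weights.} Let $\sigma\le\sigma_*$. For $0<r\ll\sigma$, put $g^r:=-(1-\varrho(|k|/r))f\in\h$. Then $W(g^r)^*KW(g^r)=K[g^r]$ tends to $K[-f]=H$ in the norm resolvent sense as $r\to0$. All the functions involved are real and $\Gamma(u_\theta)Q=Q$. Therefore
\[
e^{-\ii\theta B}W(g^r)Q=W(g^r)W(u_\theta g^r-g^r)Q.
\]
A function homogeneous of degree $-3/2$ is invariant under dilatations. Hence, for $|\theta|\le1$, the function $u_\theta g^r-g^r$ and its $\theta$-derivatives are $\mathcal O(|k|^{-3/2})$, and they are supported in two shells $|k|\simeq r$ and $|k|\simeq\sigma$. They are thus bounded in $\h$, uniformly in $r$ and $\sigma$. On $\Ran Q$ these modes are in the vacuum. It follows that $\|\la B\ra^sW(g^r)Q\|\lesssim1$. We insert this in \eqref{Bdec} and let $r\to0$.
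\end{proof}

\section{Factorization of the semigroup}\label{s3}

In this section $|v'|\le1-c$ and
\[
g:=f_{v'}-f,\qquad\|g\|_*:=\sup|k|^{3/2}|g(k)|,\qquad\beta:=\beta(v,v'),
\]
so that $H(P)[f_{v'}]-E(P)=K[g]$. We write complex times as
\[
\tau=\zeta T,\qquad T=\re\tau>0,\qquad\re\zeta=1.
\]
We choose $\sigma\le\sigma_0$ such that
\begin{equation}\label{small}
|\zeta|\sigma^{1/2}\le c_1.
\end{equation}
The small constant $c_1$ depends only on the amplitudes of the soft fields below, which remain bounded. Let $g_0:=g\one_{|k|\le\sigma}$ and $g_1:=g-g_0\in\h$. Then
\begin{equation}\label{g01}
K[g]=W(g_1)^*K[g_0]W(g_1).
\end{equation}

\subsection{Evolutions with a soft perturbation}

Let $0<\sigma_s\le\sigma$ be defined for $s$ in an interval, with $\int\sigma_s^{3/2}\d s\le4\sigma^{1/2}$. Let $Y_s$ be a measurable family of soft fields of size $\sigma_s$ and bounded amplitude. We denote by $U_Y(s_2,s_1)$ the propagator of the equation
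\[
y'=-\zeta(K+V_{Y_s})y.
\]

\begin{lemma}\label{levol}
The propagator exists and $\|U_Y(s_2,s_1)\|\lesssim1$. Let $Y'$ be a second such family, and assume that $Y_s-Y'_s$ has size $r_s\le\sigma_s$ and amplitude $A$. Then
\[
\|U_Y(s_2,s_1)-U_{Y'}(s_2,s_1)\|\lesssim A|\zeta|\Big(\sup_{[s_1,s_2]}r_s^{1/2}+\int_{s_1}^{s_2}r_s^{1/2}\sigma_s\,\d s\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{wY}, $|V_{Y_s}(u,u')|\le C\sigma_s^{1/2}\|u\|_{\sigma_s}\|u'\|_{\sigma_s}$. If $2Cc_1\le1$, Theorem \ref{lions} applies, and
\[
\frac{\d}{\d s}\|y\|^2\le-\|K^{1/2}y\|^2+2C|\zeta|\sigma_s^{3/2}\|y\|^2.
\]
Gronwall's lemma and \eqref{small} give
\[
\sup_s\|y(s)\|^2+\int\|K^{1/2}y(s)\|^2\d s\lesssim\|y(s_1)\|^2.
\]
The same bound holds for the adjoint equation. Finally, by \eqref{wY} again,
\[
|(V_{Y_s}-V_{Y'_s})(u,u')|\lesssim Ar_s^{1/2}\|u\|_{\sigma_s}\|u'\|_{\sigma_s},
\]
and the last claim follows from Duhamel's formula.
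\end{proof}

\subsection{An exact identity}

For $\gamma,\tilde\gamma\in\h$, define on finite-particle vectors
\[
D(\gamma,\tilde\gamma):=e^{-\la\tilde\gamma,\gamma\ra/2}e^{a^*(\gamma)}e^{-a(\tilde\gamma)},
\]
so that $D(\gamma,\gamma)=W(\gamma)$.

\begin{lemma}\label{lid}
Let $\gamma_s,\tilde\gamma_s\in\h$, $0\le s\le T$, be supported in $|k|\le\sigma$ and of class $\mathrm C^1$ in $s$ for each $k$. Assume that $|\gamma_s|+|\tilde\gamma_s|\lesssim|k|^{-3/2}$, and that their $s$-derivatives are $\mathcal O(|\zeta||k|^{-1/2})$. For finite-particle vectors $\varphi,\varphi'$,
\begin{equation}\label{id}
\big\la D(\tilde\gamma_T,\gamma_T)\varphi',e^{-\tau K[g_0]}D(\gamma_0,\tilde\gamma_0)\varphi\big\ra=\la\varphi',y(T)\ra,
\end{equation}
where $y(0)=\varphi$ and
\[
y'=-\Big(\zeta K[g_0+\gamma_s,g_0+\tilde\gamma_s]+a^*(\dot\gamma_s)-a(\dot{\tilde\gamma}_s)+\tfrac12\la\tilde\gamma_s,\dot\gamma_s\ra-\tfrac12\la\dot{\tilde\gamma}_s,\gamma_s\ra\Big)y.
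\]
\end{lemma}

\begin{proof}
Suppose first that $\tilde\gamma=\gamma$. The operators $W(\gamma_s)$ are uniformly bounded on $\D$, and on $\D$ we have
\[
\frac{\d}{\d s}W(\gamma_s)=W(\gamma_s)\big(a^*(\dot\gamma_s)-a(\dot\gamma_s)+\ii\im\la\gamma_s,\dot\gamma_s\ra\big).
\]
Hence $y(s)=W(\gamma_s)^*e^{-\zeta sK[g_0]}W(\gamma_0)\varphi$ solves the equation, and \eqref{id} holds.

In general, replace $(\gamma,\tilde\gamma)$ by $(z_1\gamma+z_2\tilde\gamma,\ \bar z_3\gamma+\bar z_4\tilde\gamma)$, with $|z_j|<2$. In \eqref{Kgg}, the field $Y$ is then soft of size $\sigma$. The other perturbations of $\zeta K$ are bounded from $\D$ to $\F$. By \eqref{wY} and \eqref{small}, Theorem \ref{lions} applies for all these $z$, and both sides of \eqref{id} are holomorphic in $z$. They agree when $z_3=\bar z_1$ and $z_4=\bar z_2$. So they agree everywhere, and in particular at $z=(1,0,0,1)$.
\end{proof}

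Let $U(s_2,s_1)$ be the propagator $U_Y$ on $[0,T]$ for
\begin{equation}\label{Ys}
Y_s:=Y\big(e^{-\zeta s\omega}g_0,\ e^{-\bar\zeta(T-s)\omega}g_0\big).
\end{equation}
Since $\omega\ge c|k|$, this field is soft of size $\sigma_s:=(\sigma^{-1}+\min(s,T-s))^{-1}$, with amplitude $\mathcal O(\|g\|_*)$. Put $g^\tau:=(1-e^{-\tau\omega})g_0$. Unlike $g_0$, this function belongs to $\h$.

\begin{proposition}\label{pfac}
For finite-particle vectors $\varphi,\varphi'$,
\begin{equation}\label{fac}
\la\varphi',e^{-\tau K[g_0]}\varphi\ra=e^{-\la g_0,g^\tau\ra}\big\la e^{-a(g^\tau)}\varphi',U(T,0)e^{-a(g^{\bar\tau})}\varphi\big\ra.
\end{equation}
For $\sigma T\ge1$,
\begin{equation}\label{pref}
e^{-\la g_0,g^\tau\ra}=C_g(\sigma\tau)^{-\beta}\big(1+\mathcal O((\sigma T)^{-1})\big),
\end{equation}
where $C_g>0$ does not depend on $\sigma$ or $\tau$, and $C_g\to1$ as $\|g\|_*\to0$.
\end{proposition}

\begin{proof}
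Let $g_s$ and $\tilde g_s$ be the two arguments in \eqref{Ys}. We apply Lemma \ref{lid} with $\gamma_s=g_s-g_0$ and $\tilde\gamma_s=\tilde g_s-g_0$. Then $\dot\gamma_s=-\zeta\omega g_s$ and $\dot{\tilde\gamma}_s=\bar\zeta\omega\tilde g_s$. The terms $a^*(\dot\gamma_s)-a(\dot{\tilde\gamma}_s)$ thus cancel the terms $\zeta a^*(\omega g_s)+\zeta a(\omega\tilde g_s)$ coming from \eqref{Kgg}. The generator reduces to
\[
\zeta(K+V_{Y_s})+\tfrac\zeta2\big(\la g_0,\omega g_s\ra+\la\tilde g_s,\omega g_0\ra\big).
\]
The integral of the scalar term over $[0,T]$ equals $\la g_0,g^\tau\ra$. Since $\gamma_0=\tilde\gamma_T=0$, the two operators $D$ in \eqref{id} are $e^{a(g^\tau)}$ and $e^{a(g^{\bar\tau})}$. They are bijections of the space of finite-particle vectors, and \eqref{fac} follows.

Write $\sum_\lambda|g_0|^2=|k|^{-3}b(n)$ for $|k|\le\sigma$, with $n=k/|k|$. By \eqref{beta}, $\int_{\mathbb S^2}b=\beta$. Moreover
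\[
\la g_0,g^\tau\ra=\int_{\mathbb S^2}b(n)\int_0^1\big(1-e^{-\sigma\tau(1-v\cdot n)r}\big)\frac{\d r}r\,\d n.
\]
For $\re z>0$ we have $\int_0^1(1-e^{-zr})\frac{\d r}r=\log z+\gamma_{\mathrm E}+\mathcal O(1/\re z)$, where $\gamma_{\mathrm E}$ is Euler's constant. This proves \eqref{pref}.
\end{proof}

\subsection{Large times}

Let $V_\zeta(S)$ be the propagator from $0$ to $S$ for the field $Y(e^{-\zeta s\omega}g_0,0)$, which does not depend on $T$.

\begin{lemma}\label{llim}
The limit $V_\zeta^\infty:=\lim_{S\to\infty}\Pi V_\zeta(S)$ exists in norm, and
\begin{equation}\label{Vinf}
\|V_\zeta^\infty-\Pi\|\lesssim\|g\|_*|\zeta|\sigma^{1/2}.
\end{equation}
As $T\to\infty$, $U(T,0)$ converges strongly to $(V_{\bar\zeta}^\infty)^*V_\zeta^\infty$. There is $T_0$, independent of $\zeta$ and $\sigma$, such that for $T\ge\max(T_0,\sigma^{-2})$,
\begin{equation}\label{rate}
\big\|\big(U(T,0)-(V_{\bar\zeta}^\infty)^*V_\zeta^\infty\big)Q_\sigma\big\|\lesssim|\zeta|T^{-1/4}.
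\end{equation}
\end{lemma}

\begin{proof}
We use Lemma \ref{levol} repeatedly. Compare $V_\zeta$ with the evolution for $Y'=0$. For $S'>S\ge0$, this gives
\[
\big\|V_\zeta(S')-e^{-\zeta(S'-S)K}V_\zeta(S)\big\|\lesssim\|g\|_*|\zeta|(\sigma^{-1}+S)^{-1/2}.
\]
Hence $V_\zeta^\infty$ exists, \eqref{Vinf} holds, and $\Pi V_\zeta(S)=V_\zeta^\infty+\mathcal O(|\zeta|S^{-1/2})$. In the same way, for $S<T/2$,
\begin{equation}\label{mid}
U(T-S,S)=e^{-\zeta(T-2S)K}+\mathcal O(|\zeta|S^{-1/2}).
\end{equation}
For $s\le S$, the field $Y_s-Y(e^{-\zeta s\omega}g_0,0)$ has size $(\sigma^{-1}+T/2)^{-1}$. The situation at the other end is symmetric. Therefore, for $T\geq2$,
\begin{equation}\label{ends}
\|U(S,0)-V_\zeta(S)\|+\|U(T,T-S)^*-V_{\bar\zeta}(S)\|\lesssim|\zeta|T^{-1/2}\log T.
\end{equation}
Since $e^{-\zeta TK}\to\Pi$ strongly, the strong convergence follows by letting first $T\to\infty$ and then $S\to\infty$.

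To prove \eqref{rate}, take $S=T^{1/2}$. By the preceding estimates, it is enough to show that
\[
\big\|e^{-\zeta(T-2S)K}(1-\Pi)U(S,0)Q_\sigma\big\|\lesssim|\zeta|T^{-1/4}.
\]
Let $r:=8c^{-1}T^{-3/4}$. If $T_0$ is large, then $r\le\sigma_s$ on $[0,S]$. The spectral subspace $K>T^{-3/4}$ contributes $\mathcal O(e^{-T^{1/4}/2})$. By Corollary \ref{chardy}, the rest is bounded by
\[
Cr^{1/2}+\|(1-Q_r)U(S,0)Q_\sigma\|.
\]
Define $Y'_s$ by restricting the form factors of $Y_s$ to $|k|>r$ and subtracting $\Phi(\eta^r)$. Then $w+Y_s'$ neither creates nor annihilates photons with $|k|\le r$. So $U_{Y'}$ commutes with $Q_r$, and $(1-Q_r)U_{Y'}Q_\sigma=0$. Since $Y_s-Y_s'$ has size $r$, Lemma \ref{levol} gives
\[
\|(1-Q_r)U(S,0)Q_\sigma\|\lesssim|\zeta|r^{1/2}\log T.
\]
As $r^{1/2}\log T\lesssim T^{-1/4}$, the proof is complete.
\end{proof}

To use \eqref{fac} for a dressed electron, we must control exponentials of annihilation operators on it. This also follows from Lemma \ref{lid}.

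\begin{lemma}\label{ldress}
Let $P'$ be regular, with velocity $v'$, and let $\psi'$ be a normalized dressed electron of momentum $P'$. Let $\zeta=1$ and let $\sigma$ be small enough, uniformly on $\mathcal R_n$. Then
\[
\sum_j\frac1{j!}\|a(g^T)^j\psi'\|<\infty.
\]
As $T\to\infty$, the vector $e^{-a(g^T)}\psi'$ converges to a limit $\psi'_g$, and $\|\psi'_g-\psi'\|\lesssim\|g\|_*$.
\end{lemma}

\begin{proof}
Primes refer to $P'$, and we take the same constant $c$ for $P$ and $P'$. By \eqref{QPi}, there is $\varphi\in\Ran Q_\sigma$ with $\Pi'\varphi=\psi'$ and $\|\varphi\|\le2$.

Let $\gamma=zg^T$ with $|z|\le2$. We apply Lemma \ref{lid} to $K'$ on $[0,S]$, with $g_0$ replaced by $0$, with $\gamma_s=0$, and with $\tilde\gamma_s=e^{-(S-s)\omega'}\gamma$. The terms $a(\omega'\tilde\gamma_s)$ cancel. Since $e^{-a(\tilde\gamma_0)}$ is the identity on $\Ran Q_\sigma$, we get, for finite-particle $\varphi'$,
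\[
\big\la e^{a^*(\gamma)}\varphi',e^{-SK'}\varphi\big\ra=\la\varphi',U'_\gamma(S,0)\varphi\ra.
\]
Here $U'_\gamma$ is the propagator for the field $Y'(0,\tilde\gamma_s)$, of size $(\sigma^{-1}+S-s)^{-1}$. The identity is first obtained for finite-particle $\varphi\in\Ran Q_\sigma$, and extends by continuity.

Let $S\to\infty$. By Lemma \ref{levol}, $|\la e^{za^*(g^T)}\varphi',\psi'\ra|\lesssim\|\varphi'\|$ for $|z|\le2$. Cauchy's estimates then give $\|a(g^T)^j\psi'\|\lesssim2^{-j}j!$. In addition, $e^{a(\gamma)}\psi'$ is the weak limit of $U'_\gamma(S,0)\varphi$.

For $T'>T$, the fields attached to $\gamma=-g^T$ and to $\gamma=-g^{T'}$ differ by a field of size $(\sigma^{-1}+T+S-s)^{-1}$. Lemma \ref{levol} gives
\[
\|e^{-a(g^T)}\psi'-e^{-a(g^{T'})}\psi'\|\lesssim T^{-1/2}\log T.
\]
This proves the convergence. Comparing with $\gamma=0$ gives the last bound.
\end{proof}

\section{Proof of the main theorems}\label{s4}

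\subsection{Proof of the threshold law for the spectral density}

We prove Theorem \ref{t1}. Here $v'=0$, $g=-f$ and $H=K[g]$. Given $\zeta$, choose
\[
\sigma:=\min(\sigma_*,\sigma_0,c_1^2|\zeta|^{-2}).
\]
The range of $W(g_1)Q$ lies in $\Ran Q_\sigma$, where the exponentials in \eqref{fac} act as the identity. By \eqref{g01} and \eqref{fac},
\[
Qe^{-\tau H}Q=e^{-\la g_0,g^\tau\ra}\,QW(g_1)^*U(T,0)W(g_1)Q.
\]
By \eqref{pref} and Lemma \ref{llim}, $\tau^\beta Qe^{-\tau H}Q$ converges on the ray $\tau=\zeta T$ to
\begin{equation}\label{Zdef}
\Z:=C_g\sigma^{-\beta}\,QW(g_1)^*(V_{\bar\zeta}^\infty)^*V_\zeta^\infty W(g_1)Q.
\end{equation}

The operator $\Z$ does not depend on $\zeta$. Indeed, the functions $(j\tau)^\beta Qe^{-j\tau H}Q$, $j\in\mathbb N$, are holomorphic and locally uniformly bounded in $\re\tau>0$. By Vitali's theorem their limit is holomorphic. It is constant on rays, hence constant.

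Taking $\zeta=1$, we see that $\Z\ge0$ and that its rank is at most $d$. If $\sigma_*$ is small, then $\sigma=\sigma_*$, and $W(g_1)$ is unitary on $\Ran Q$. By \eqref{Vinf} and \eqref{QPi}, $V_1^\infty Q\Pi=\Pi+\mathcal O(\sigma_*^{1/2})$. In that case $\Z$ has rank $d\ge1$.

Consider the operator-valued measure
\[
\nu(\d\eps):=Q\one_{\d\eps}(H)Q-\Gamma(\beta)^{-1}\eps^{\beta-1}\Z\,\d\eps
\]
on $[0,\infty)$. Its Laplace transform is $\hat\nu(\tau)=Qe^{-\tau H}Q-\tau^{-\beta}\Z$. Since $\hat\nu(T)\to0$, it has no atom at $0$. We claim that
\begin{equation}\label{lap}
\|\hat\nu(\zeta T)\|\lesssim|\zeta|^{4\beta+1}T^{-\beta-\frac14},\qquad T\ge1,\quad\re\zeta=1.
\end{equation}
For $T\ge\max(T_0,\sigma^{-2})$ this follows from \eqref{pref} and \eqref{rate}. Otherwise $T\lesssim|\zeta|^4$, and it follows from $\|\hat\nu\|\lesssim1$.

We now use a dyadic decomposition. Let $F\in\mathrm C_0^\infty(I)$ satisfy $\sum_{j\in\mathbb Z}F(2^j\eps)=1$ for $\eps>0$. For small $r=2^{-j}$, put
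\[
\nu_r(t):=\int F(\eps/r)e^{-\ii t\eps}\nu(\d\eps).
\]
Write $F(x)e^x=\int\tilde F(s)e^{-\ii sx}\d s$, with $\tilde F$ in the Schwartz class. By \eqref{lap},
\[
\|\nu_r(t)\|=\Big\|\int\tilde F(s)\,\hat\nu\big(r^{-1}(1+\ii s+\ii rt)\big)\d s\Big\|\lesssim r^{\beta+\frac14}\la rt\ra^{4\beta+1}.
\]
On the other hand, Proposition \ref{pscale} gives $\|\nu_r(t)\|\lesssim\la rt\ra^{-l}$, for any $l$ and all $r$ small enough depending on $l$. We take the geometric mean of these two bounds, with the weight $(8\beta+2)^{-1}$ on the second one. For $l$ large, we obtain
\[
\|\nu_r(t)\|\lesssim r^{\beta+\frac18}\la rt\ra^{-n-2}.
\]
By Fourier inversion, $F(\cdot/r)\nu$ has a $\mathrm C^n$ density, whose $i$th derivative is $\mathcal O(r^{\beta+\frac18-1-i})$. Summing over $r$ proves Theorem \ref{t1}. \qed

\subsection{Proof of the limiting absorption principle and of the local decay}

Apply Theorem \ref{t1} with $n>\beta+2$. Let $\rho_1$ be the density of $\nu$, and let $\chi$ be as in Theorem \ref{t2}.

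In $\int\chi(\eps)\rho_1(\eps)e^{-\ii t\eps}\d\eps$ we insert a smooth partition of unity at $\eps=1/t$. The lower part is $\mathcal O(t^{-\beta-1/8})$ by the bound on $\rho_1$. So is the upper part, after $n$ integrations by parts. Moreover,
\[
\frac1{\Gamma(\beta)}\int_0^\infty\chi(\eps)\eps^{\beta-1}e^{-\ii t\eps}\d\eps=(\ii t)^{-\beta}+\mathcal O(t^{-\infty}).
\]
This proves Theorem \ref{t2}.

The boundary values in Corollary \ref{c1} exist because $\rho$ is of class $\mathrm C^1$. If $\beta>1$, then $\chi\rho$, extended by $0$, is H\"older continuous on $\R$. Its Cauchy transform is therefore bounded. If $\beta<1$, the bounds on $\rho_1$ and $\rho_1'$ show that the Cauchy transform of $\chi\rho_1$ is $\mathcal O(|z|^{\beta-7/8}+|\log|z||)$. It remains to use
\[
\frac1{\Gamma(\beta)}\int_0^\infty\frac{\eps^{\beta-1}}{\eps-z}\,\d\eps=\Gamma(1-\beta)(-z)^{\beta-1},
\]
and the fact that energies away from $0$ contribute $\mathcal O(1)$. \qed

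\subsection{Proof of the Bloch--Nordsieck formula}

Take $\zeta=1$ and fix $\sigma$ small. The operators $W(g_1)$ and $a(g^T)$ act on different modes, so they commute. By Lemma \ref{ldress} and truncation of the photon number, \eqref{fac} holds for $\varphi=\varphi'=W(g_1)\psi'$. With \eqref{g01}, this reads
\[
\int e^{-T\eps}\mu(\d\eps)=e^{-\la g_0,g^T\ra}\big\la W(g_1)e^{-a(g^T)}\psi',\,U(T,0)W(g_1)e^{-a(g^T)}\psi'\big\ra.
\]
By \eqref{pref} and Lemmas \ref{llim} and \ref{ldress},
\begin{equation}\label{Z}
T^\beta\int e^{-T\eps}\mu(\d\eps)\longrightarrow Z:=C_g\sigma^{-\beta}\|V_1^\infty W(g_1)\psi'_g\|^2.
\end{equation}
Theorem \ref{t3} follows from Karamata's theorem. \qed

\begin{proof}[Proof of Proposition \ref{ppos}]
The number $\sigma$ and the constants in \eqref{apsi}, \eqref{Vinf} and Lemma \ref{ldress} are uniform on $\mathcal R_n$. In both limits $\|g\|_*\to0$. For $\alpha\to0$ this is clear. For $P'\to P$, the first condition in \eqref{reg} and the concavity of $E(P)-P^2/2$ give $|v-v'|\lesssim|P-P'|$.

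Hence $C_g\sigma^{-\beta}\to1$ and $\|g_1\|\to0$. By \eqref{apsi}, the mean photon number of $\psi'$ is bounded, so $\|W(g_1)\psi'-\psi'\|\to0$. Formulas \eqref{Zdef} and \eqref{Z} then give
\[
\la\Omega,\Z\Omega\ra=\|\Pi\Omega\|^2+o(1),\qquad Z=\|\Pi\psi'\|^2+o(1).
\]

As $\alpha\to0$, \eqref{apsi} shows that all normalized ground states are within $\mathcal O(\sqrt\alpha)$ of $\C\Omega$. So both norms tend to $1$.

As $P'\to P$, the vectors $\psi'$ form a precompact family by Lemma \ref{lcomp}, and $K'\to K$ as forms on $\D$. Every limit point of the $\psi'$ thus lies in $\ker K$, and $\|\Pi\psi'\|\to1$.
\end{proof}

\appendix

\section{Properties of the mass shell and of the ground states}\label{aA}

The convexity argument in the first proof goes back to \cite{Fr}; see also \cite{LMS,HS}.

\begin{proof}[Proof of Lemma \ref{lreg}]
The function $E(P)-P^2/2$ is an infimum of affine functions, hence concave. By Alexandrov's theorem, $E$ is twice differentiable almost everywhere. At such a point the first condition in \eqref{reg} holds for small $q$. It then holds for all $q$, because $E\ge0$.

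For a unit vector $n$, we have $H(P)\ge\frac12n\cdot(P-P_f+\Phi(h))+H_f-\frac18$. Hence $E(P)\ge|P|/2-C$, and the set of minimizers of $E$ is compact and non-empty. Let $P_0$ be a minimizer and $r:=|P-P_0|$. By concavity, $E(P)\le E(P_0)+r^2/2$. We claim that
\[
E(P+q)\ge E(P)-r|q|\qquad\text{for all }q.
\]
This is clear if $|q|\ge r$. If $q=sq_1$ with $|q_1|=r$ and $0<s<1$, concavity gives
\[
E(P+q)\ge(1-s)E(P)+sE(P+q_1)-\tfrac12s(1-s)r^2\ge E(P)-sr^2,
\]
which proves the claim.

Thus almost every $P$ at distance less than $1$ from a minimizer is regular. It is known that $0$ is a minimizer (see \cite{Hi} and \cite[Chapter 15]{Sp}), and the first assertion follows. For the second, choose a minimizer $P_0$ of maximal norm. The Lipschitz function $E$ is not constant on the unit ball around $P_0$, so $\nabla E\neq0$ on a subset of positive measure.
\end{proof}

The next proof uses the pull-through formula and compactness, in the spirit of \cite{GLL,HS}. We set $K_{>0}:=K$, and regard $\F_{>\sigma}$ as a subspace of $\F$.

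\begin{lemma}\label{lcomp}
Let $\sigma_j\ge0$ tend to $0$. Let $u_j\in\F_{>\sigma_j}$ be normalized, with spectral support for $K_{>\sigma_j}$ in an interval $[\mu_j-\sigma_j^2,\mu_j]$, where $\mu_j\le c\sigma_j/4$. Then $(u_j)$ is precompact. This remains true if $P$ is replaced by a convergent sequence $P_j$ with $(\alpha,P_j)\in\mathcal R_n$. Moreover, \eqref{apsi} holds.
\end{lemma}

\begin{proof}
We drop the index $j$. For almost every $|k|>\sigma$, the pull-through formula reads
\begin{equation}\label{pull}
\big(K_{>\sigma}(-k)+\omega(k)-\mu\big)a(k)u=a(k)(K_{>\sigma}-\mu)u-\eta(k)\cdot\big(w_{>\sigma}-\tfrac k2\big)u.
\end{equation}
To justify it, let $\varphi\in D(K_{>\sigma})=D(K_{>\sigma}(-k))$, let $\gamma\in\h$ have compact support in $\{|k|>\sigma\}$, and differentiate at $s=0$ the identity
\[
\la K_{>\sigma}\varphi,W(s\gamma)u\ra=K_{>\sigma}[s\gamma]\big(W(s\gamma)^*\varphi,u\big).
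\]
This gives \eqref{pull} tested against $\gamma$ and $\varphi$. One then lets $\varphi$ run through a countable core.

By \eqref{Kq} and \eqref{eq2}, the operator on the left of \eqref{pull} is at least $c|k|/2$. Call its inverse $R_k$. Taking $|q|^2=|k|$ in \eqref{Kq}, we get
\[
\pm w_{>\sigma}\lesssim|k|^{-1/2}(K_{>\sigma}+|k|).
\]
Together, these two facts give $R_k^{-1}\gtrsim K_{>\sigma}+|k|$ for small $|k|$. Hence, for such $k$,
\[
\|R_kw_{>\sigma}u\|\lesssim|k|^{-1}\|(K_{>\sigma}+|k|)^{1/2}u\|\lesssim|k|^{-1/2}.
\]
For the other $k$ in $\operatorname{supp}\kappa$ the same bound is clear. The second term in \eqref{pull} thus contributes to $a(k)u$ a vector of norm $\mathcal O(\sqrt\alpha|k|^{-1})$, supported in $\operatorname{supp}\kappa$. The first term vanishes if $\sigma=0$, which proves \eqref{apsi}. If $\sigma>0$, its contribution has norm in $\mathrm L^2(\d k;\F)$ at most
\[
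C\sigma^{-3/2}\|H_f^{1/2}(K_{>\sigma}-\mu)u\|\lesssim\sigma^{1/2}.
\]

On each compact set away from $k=0$, the resolvent equation shows that $k\mapsto R_k(w_{>\sigma}-k/2)u$ is Lipschitz, uniformly for large $j$. The function $\eta$ is fixed, or converges in $\mathrm L^2$. So the functions $k\mapsto a(k)u_j$ are bounded, tight and equicontinuous under translations in $\mathrm L^2(\d k;\F)$. In particular the mean photon number is bounded. By symmetry and the Kolmogorov--Riesz theorem, each $n$-photon component of $(u_j)$ is precompact. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pgap}]
Lemma \ref{lcomp} with $\sigma_j=0$ gives \eqref{apsi} and $d<\infty$. Let $d_\sigma$ be the rank of $\one_{(-\infty,c\sigma/4]}(K_{>\sigma})$.

We first show that $d_\sigma\ge1$ for small $\sigma$. By \eqref{KKs}, $\inf\spec K_\sigma\lesssim\sigma^{3/2}$. Fibers with $\sum|k_i|\ge\sigma$ have energy at least $c\sigma/2$. In the other fibers, \eqref{fib} and Lemma \ref{lcut} give
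\[
K_\sigma\ge K_{>\sigma}-C\sigma^{1/2}(K_{>\sigma}+\sigma).
\]
Hence $\inf\spec K_{>\sigma}\lesssim\sigma^{3/2}$.

Suppose next that $d_{\sigma_j}\ge d'$ for a finite $d'$ and a sequence $\sigma_j\to0$. Cutting the spectrum into short intervals, we find $d'$ orthonormal vectors as in Lemma \ref{lcomp}. Along a subsequence they converge to $d'$ orthonormal vectors. Their mean energies for $K$ are at most $c\sigma_j/4+C\sigma_j^2$. By lower semicontinuity, the limits belong to $\ker K$. Thus $d\ge1$, and $d_\sigma\le d$ for small $\sigma$.

Finally, let $\psi\in\ker K$ be normalized. By \eqref{QPi}, $\|Q_\sigma\psi\|^2\ge1-C\sigma$. By Lemma \ref{lcut} and \eqref{KKs},
\[
\la Q_\sigma\psi,K_{>\sigma}Q_\sigma\psi\ra\le\la\psi,K_\sigma\psi\ra+C\sigma^2\lesssim\sigma^{3/2}.
\]
The min-max principle gives $d$ eigenvalues in $[-C\sigma^2,C\sigma^{3/2}]$.
\end{proof}

\section{Multiple commutator estimates}\label{aB}

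The flow does not preserve $\D$, because it acts on the soft part of $P_f$ only. Each commutator with $B$ costs a power of the soft energy $m:=M/\sigma\ge1$. The $n$th power of the resolvent in $G$ is there to absorb these losses.

\begin{proof}[Proof of Lemma \ref{lcomm}]
Put
\[
R_0:=(K_\sigma/\sigma+1)^{-1},\qquad\Delta:=(K-K_\sigma)/\sigma,\qquad X:=R_0^{1/2}\Delta R_0^{1/2}.
\]
By Lemma \ref{lcut}, $R_0$ commutes with $m$ and $R_0\lesssim m^{-1}$. By \eqref{KKs}, $\|X\|\le C\sigma^{1/2}$. Moreover, $X$ changes $m$ by at most $2$.

If a bounded operator $Y$ changes $m$ by at most $b$, we can decompose it according to the integer part of $m$. This gives
\begin{equation}\label{band}
\|m^aYm^{-a}\|\le C_a(1+b)^{|a|+1}\|Y\|,\qquad a\in\R.
\end{equation}

Conjugation by $\Gamma(u_\theta)$ replaces each soft momentum $k_i$ by $\phi_\theta(k_i)$, and $\eta^\sigma$ by $u_\theta\eta^\sigma$. On a subspace where $m$ is bounded, $K_\sigma$ and $\Delta$ thereby become norm-smooth families of forms on a fixed domain. We denote their derivatives at $\theta=0$ by a superscript $(j)$. For $j\ge1$, the flow satisfies $|\partial_\theta^j\phi_\theta(k)|\lesssim|k|$ and $|\partial_\theta^ju_\theta\eta^\sigma|\lesssim|k|^{-1/2}\one_{|k|\le\sigma}$. In particular $|p^{(j)}|\lesssim\sigma m$.

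The form $K_\sigma^{(j)}$ is a combination of the terms $w_\sigma\cdot p^{(j)}$, $p^{(i)}\cdot p^{(j-i)}$ and $(\sum\omega)^{(j)}$. The form $\sigma\Delta^{(j)}$ is a combination of products of a field $\Phi(\xi)$ with $w_\sigma$, with some $p^{(i)}$, or with another such field, where $|\xi|\lesssim|k|^{-1/2}\one_{|k|\le\sigma}$. By Lemma \ref{lcut}, \eqref{aN}, \eqref{wN} and \eqref{band},
\begin{equation}\label{der}
\big\|m^{-1}R_0^{1/2}\sigma^{-1}K_\sigma^{(j)}R_0^{1/2}\big\|\le C_j,\qquad\big\|m^{-1}R_0^{1/2}\Delta^{(j)}R_0^{1/2}\big\|\le C_j\sigma^{1/2}.
\end{equation}
The first operator commutes with $m$, and the second changes $m$ by at most $2$.

We expand each of the $n$ resolvents in $G$ as
\[
\sum_i(-1)^iR_0(\Delta R_0)^i=R_0^{1/2}\sum_i(-X)^iR_0^{1/2}.
\]
There are at most $(J+1)^n$ resulting terms with $J$ factors $\Delta$ in total. The term with $J=0$ is $G_0$.

Take one such term, between vectors on which $m$ is bounded, and differentiate it $j\le n$ times. Leibniz' rule produces at most $C_n(J+1)^n$ products. Each product contains at most $n$ differentiated factors, which are of order $m$ by \eqref{der}. It also contains the $2n$ outer factors $R_0^{1/2}$, each of order $m^{-1/2}$. These special factors are separated by boundedly many powers of $X$, each of which changes $m$ by at most $2J$. We move the powers of $m$ across them with \eqref{band}, so that the positive powers are compensated. The derivative of the term is then bounded by
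\[
C_n(J+1)^{C_n}(C\sigma^{1/2})^J.
\]

The vectors on which $m$ is bounded form a dense space, invariant under $\Gamma(u_\theta)$. The same bound therefore holds at every $\theta$, and each term is of class $\mathrm C^n(B)$. For small $\sigma$ the series over $J$ converges together with its commutators up to order $n$. The terms with $J\ge1$ add up to $\mathcal O(\sigma^{1/2})$.
\end{proof}

\end{document}
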